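\documentclass{amsart}
\usepackage{a4,amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\Cn}{\mathbb{C}^n}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\leb}{\mathcal{L}^{2n+1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\scal}[2]{\langle{#1},{#2}\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The sharp isodiametric inequality in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isodiametric problem in the Heisenberg group $\hn$ with its Carnot-Carath\'eodory distance, for every $n\geq1$ and with no symmetry assumption. The Euclidean convex hull of a ball has the largest measure among all sets of the same diameter. We also find all compact maximizers: up to left translations and dilations, they are obtained from this convex hull by sliding vertically the fibers of its flat part, under an explicit gradient constraint. This determines the ratio between the Haar measure and the $(2n+2)$-dimensional Hausdorff measure.
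\end{abstract}

\maketitle

\section{Introduction}

By theorems of Bieberbach~\cite{bieberbach} and Urysohn~\cite{urysohn}, no subset of a Euclidean space has more volume than a ball of the same diameter. This paper treats the corresponding question in the Heisenberg group $\hn=\Cn\times\R$, with the Carnot-Carath\'eodory distance $d$ and the Haar measure $\leb$ (definitions are given in Section~\ref{sec:prelim}). The problem is to compute the \textit{isodiametric constant}
\[
C_I=\sup\{\leb(E)/(\diam E)^{2n+2}~;~0<\diam E<+\infty\}
\]
and to describe the class $\I$ of compact sets attaining the supremum, the \textit{isodiametric sets}.
\smallskip

Rigot~\cite{rigot} proved that $\I$ is nonempty and contains no ball. She also showed that $C_I$ is the ratio between $\leb$ and the Hausdorff measure $\mathcal H^{2n+2}$, and that it determines the density constant of the Besicovitch $1/2$-problem in $(\hn,d)$.
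\smallskip

The closest earlier work is that of Leonardi, Rigot and Vittone~\cite{lrv}. Besides a Lipschitz regularity theorem for sets in $\I$, they solved the problem restricted to sets invariant under all rotations $z_j\mapsto e^{i\theta_j}z_j$. In that class the Euclidean convex hull $A$ of the ball $\overline B(0,1/2)$ is a maximizer, and it is the Steiner symmetrization of every compact maximizer of diameter one \cite[Theorem~4.4]{lrv}. They also found small perturbations of $A$ with the same measure and diameter \cite[Proposition~4.5]{lrv}. The unrestricted problem was left open, and to our knowledge it has remained open for every $n$; see also the survey~\cite{gj}. Solutions of the isoperimetric problem in $\hn$ have recently been announced in \cite{ckl1,ckl2}; that is a different question and we do not use them.
\smallskip

Our first result removes the symmetry assumption. We prove that
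\[
\leb(E)\leq\leb(A)\,(\diam E)^{2n+2}
\]
for every bounded measurable set $E\subset\hn$, see Theorem~\ref{thm:main}. Hence $C_I=\leb(A)$. In $\mathbb H^1$ this gives
\[
C_I=\frac1{6\pi^2}-\frac1{24}+\frac{\pi}{24}\int_0^\pi\frac{\sin s}{s}\,ds=0.2176\ldots,
\]
and Corollary~\ref{cor:constant} contains the formula for all $n$.
\smallskip

Our second result describes $\I$ completely. Write $A=\{[z,t]~;~|z|\leq1/2,~2|t|\leq\ell(|z|)\}$; the profile $\ell$ is constant on $[0,1/\pi]$. The isodiametric sets of diameter one are exactly the left translates of the sets
\[
A_f=\{[z,t]\in\hn~;~|z|\leq1/2,~2|t-f(z)|\leq\ell(|z|)\},
\]
where $f$ is Lipschitz, vanishes for $|z|\geq1/\pi$, and satisfies $|\nabla f(z)+2iz|\leq2/\pi$ for a.e.\ $|z|<1/\pi$. See Theorem~\ref{thm:class}.
\smallskip

The proof does not symmetrize $E$. For each $\rho$ we choose a set $C\subset\Cn$ of Euclidean diameter $2\rho$ above which the fibers of $E$ have the largest total length. One may take $C$ of constant width, and a first variation bounds the growth of the maximum in $\rho$ by an integral over pairs of antipodal points of $\p C$. We estimate this integral separately on each circle $\{e^{i\theta}\xi\}$ of normals, by matching the top of one fiber with the bottom of another and applying the diameter bound. This matching is the elementary half of Kantorovich duality. Since $C$ need not be a ball, the matching produces an error, which Wirtinger-type inequalities show to be smaller than the accompanying loss in the Jacobian.
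\smallskip

Section~\ref{sec:prelim} collects the facts we need about $d$, about the profile $\ell$ and about bodies of constant width. The inequality is proved in Section~\ref{sec:ineq}. Section~\ref{sec:sets} treats the equality cases and draws some consequences.

\section{Notations and preliminary results}\label{sec:prelim}

\subsection{The Heisenberg group}
We use the normalizations of~\cite{lrv}. For $z,w\in\Cn$ put $z\overline w=\sum_jz_j\overline w_j$ and $\scal zw=\operatorname{Re}z\overline w$, so that $\im z\overline w=\scal z{iw}$. Gradients and orthogonality refer to this real scalar product. The unit sphere of $\Cn$ is denoted by $S$ and its surface measure by $\sigma$. The group law is
\[
[z,t]\cdot[z',t']=[z+z',t+t'+2\im z\overline{z}'].
\]
The distance $d$ is the Carnot-Carath\'eodory distance for which the fields $\p_{x_j}+2y_j\p_t$ and $\p_{y_j}-2x_j\p_t$ are orthonormal. It is left invariant. The dilation $[z,t]\mapsto[\lambda z,\lambda^2t]$ multiplies $d$ by $\lambda$ and $\leb$ by $\lambda^{2n+2}$.

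\subsection{Description of balls and consequences}
It is classical (see \cite{gaveau} and \cite[Section~2.3]{lrv}) that
\[
\overline B(0,1)=\{[z,t]~;~|z|\leq1,~|t|\leq h(|z|)\},\qquad
h\Big(\frac{\sin\psi}\psi\Big)=\frac{2\psi-\sin2\psi}{2\psi^2}\quad(0<\psi\leq\pi),
\]
with $h(1)=0$ and $h(r)=1/\pi+2r/\pi+O(r^2)$ as $r\to0$. Therefore $d([z,t],[w,s])\leq1$ if and only if
\begin{equation}\label{e:ball}
|z-w|\leq1\quad\text{and}\quad|t-s+2\im z\overline w|\leq h(|z-w|).
\end{equation}

For $\psi\in(0,\pi)$ we introduce the real quadratic form on $\Cn\times\Cn$
\[
Q_\psi(z,w)=-\cot\psi\,|z-w|^2-2\im z\overline w .
\]
Expanding the squares gives
\begin{align}
Q_\psi(z,w)&=\tan\tfrac\psi2\,(|z|^2+|w|^2)-|e^{i\psi}z-w|^2/\sin\psi\label{e:Q1}\\
&=-\cot\tfrac\psi2\,(|z|^2+|w|^2)+|e^{i\psi}z+w|^2/\sin\psi.\label{e:Q2}
\end{align}

\begin{lem}\label{lem:dist}
If $d([z,t],[w,s])\leq D$, then $t-s\leq D^2/\psi+Q_\psi(z,w)$ for all $\psi\in(0,\pi)$. If the distance equals $D$ and $|z-w|=D\sin\psi/\psi$, then equality holds for this $\psi$, possibly after exchanging the two points.
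\end{lem}

\begin{proof}
By dilation we may take $D=1$. For $0<r<1$ the function $\psi\mapsto1/\psi-r^2\cot\psi$ has derivative $r^2/\sin^2\psi-1/\psi^2$. Its minimum is thus attained where $\sin\psi/\psi=r$, and it equals $h(r)$. By continuity the function is at least $h(r)$ for $r=0,1$ as well. Now apply \eqref{e:ball}.
\end{proof}

For a Lipschitz curve $c$ in $\Cn$, defined on a compact interval, set
\[
J(c)=\int\big(2\scal{ic}{\dot c}-|\dot c|^2\big)\,d\theta .
\]
If $c=\sum_{k\text{ even}}c_ke^{ik\theta}$ is $\pi$-periodic, then over one period
\begin{equation}\label{e:J}
J(c)=-\pi\sum_{k\text{ even}}k(k-2)|c_k|^2\leq0 .
\end{equation}

\begin{lem}\label{lem:action}
The following statements hold.
\begin{itemize}
\item[(i)] For $\delta\in(0,\pi)$, $Q_\delta(z,w)$ is the maximum of $J$ over curves going from $z$ to $w$ in time $\delta$.
\item[(ii)] If $\delta_1,\dots,\delta_k\in(0,\pi)$ have sum $\pi$ and $z_k=z_0$, then $\sum_{j=1}^kQ_{\delta_j}(z_{j-1},z_j)\leq0$.
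\end{itemize}
\end{lem}

\begin{proof}
Writing $c=e^{i\theta}u$ on $[0,\delta]$ gives $J(c)=\int_0^\delta(|u|^2-|\dot u|^2)$. As $\delta<\pi$, this functional is concave on curves with fixed endpoints. It is maximal when $\ddot u+u=0$, with value
\[
\frac{2\scal{z}{e^{-i\delta}w}-\cos\delta\,(|z|^2+|w|^2)}{\sin\delta}=Q_\delta(z,w).
\]
For (ii), concatenate the maximizing curves and use \eqref{e:J}.
\end{proof}

\subsection{The profile of $A$}
To each $\rho\in(1/\pi,1/2)$ we associate the numbers $\vp,\alpha\in(0,\pi)$ and $\ell(\rho)$ given by
\[
\rho=\frac{\sin(\vp/2)}{\vp},\qquad\alpha=\pi-\vp,\qquad\ell(\rho)=\frac{\vp-\sin\vp}{\vp^2}.
\]
We extend $\ell$ continuously by $\ell=1/\pi$ on $[0,1/\pi]$ and $\ell(1/2)=0$, and put
\[
A=\{[z,t]\in\hn~;~|z|\leq1/2,~2|t|\leq\ell(|z|)\}.
\]
This is the set $A_1$ of \cite{lrv}. Since $\ell(\rho)=h(2\rho)/2$ for $\rho\geq1/\pi$, it coincides with $\overline B(0,1/2)$ above $\{|z|\geq1/\pi\}$.

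For $\rho\in(1/\pi,1/2)$ and $\delta\in(0,\pi]$ set
\[
m(\delta)=\frac1\delta-2\rho^2\cot\frac\delta2,\qquad M(\delta)=\frac\delta\vp+\frac\vp\delta-1=1+\frac{(\delta-\vp)^2}{\vp\delta}.
\]
One has $m(\vp)=\ell(\rho)$ and $m'(\vp)=0$, and consequently
\begin{equation}\label{e:lprime}
\ell'(\rho)=-4\rho\cot(\vp/2)<0 .
\end{equation}

\begin{lem}\label{lem:elem}
Let $\rho\in(1/\pi,1/2)$.
\begin{itemize}
\item[(i)] $m(\delta)\leq\ell(\rho)M(\delta)$ for all $\delta\in(0,\pi]$.
\item[(ii)] The number
\[
\kappa=\frac{\rho^2}{\ell(\rho)}\min\Big(\frac58\tan\frac\vp2,~\frac52\alpha\Big)
\]
satisfies $\kappa<0.86$. If $\vp\leq2\pi/3$, then $\kappa<2/3$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $\ell=\ell(\rho)$. The function $G(\delta)=\delta(m(\delta)-\ell)$ satisfies $G(\vp)=G'(\vp)=0$. The Taylor coefficients of $2-\delta\cot(\delta/2)$ are nonnegative, so $G''$ is nondecreasing. By Taylor's formula with integral remainder, so is $G(\delta)/(\delta-\vp)^2$. It thus suffices to check that its value $(1-\pi\ell)/\alpha^2$ at $\delta=\pi$ is at most $\ell/\vp$. This is equivalent to
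\[
\sin\vp\leq\frac{\pi\vp\alpha}{\pi^2-\vp\alpha}.
\]
The last inequality is symmetric in $\vp$ and $\alpha$, so we may assume $x=\vp/\pi\leq1/2$. It then reads $\sin(\pi x)/(\pi x)\leq(1-x^2)/(1+x^3)$. Euler's product formula and $x<\pi^2/6-1$ give
\[
\frac{\sin\pi x}{\pi x}\leq(1-x^2)\,e^{-(\pi^2/6-1)x^2}\leq(1-x^2)\,e^{-x^3}\leq\frac{1-x^2}{1+x^3}.
\]

(ii) We have $\kappa=\min(\kappa_1(\vp),\kappa_2(\alpha))$, where
\[
\kappa_1(\vp)=\frac58\,\frac{\sin^2(\vp/2)\tan(\vp/2)}{\vp-\sin\vp},\qquad
\kappa_2(\alpha)=\frac52\,\frac{\alpha\cos^2(\alpha/2)}{\pi-\alpha-\sin\alpha}.
\]
The numerator and denominator of the fraction in $\kappa_1$ vanish at $0$, and the quotient of their derivatives is the increasing function $\frac12+\frac14\cos^{-2}(\vp/2)$. Hence $\kappa_1$ is increasing. On $[0,0.7]$ the numerator of $\kappa_2$ increases and its denominator decreases. The claim now follows from the three values
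\[
\kappa_1(2\pi/3)=0.6609\ldots,\qquad\kappa_1(\pi-0.7)=0.8406\ldots,\qquad\kappa_2(0.7)=0.8591\ldots\qedhere
\]
\end{proof}

\subsection{Bodies of constant width}\label{sub:width}
A convex body $C\subset\Cn$ with support function $H$ has constant width $2\rho$ if $H(x)+H(-x)=2\rho|x|$ for all $x$. Every set of Euclidean diameter at most $2\rho$ is contained in such a body \cite[Chapter~7]{eggleston}.

For such a body both $H$ and $2\rho|x|-H$ are convex, so $H$ is locally $C^{1,1}$ away from the origin (see also \cite{howard}). Thus $T=\nabla H|_S$ is a Lipschitz map of $S$ onto $\p C$, and $T(x)$ is the unique point of $C$ with outer normal $x$. Since $T(x)-T(-x)=2\rho x$, we can write
\[
T(x)=\rho\,(x+v(x)),\qquad v(-x)=v(x).
\]
For a.e.\ $x\in S$ the differential $W(x)$ of $v$ is a symmetric endomorphism of $x^\perp$, and $D^2H(\pm x)=\rho(I\pm W(x))$ on $x^\perp$. Therefore $-I\leq W\leq I$, and the Jacobian of $T$ is
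\begin{equation}\label{e:jac}
\operatorname{Jac}T(\pm x)=\rho^{2n-1}\det(I\pm W(x)).
\end{equation}

The next lemma is a one-sided form of Aleksandrov's variational lemma. The weighted version and the method of proof are known, see \cite{hlyz} and \cite[Lemma~2.7]{kl}. We include the argument because our weight is only semicontinuous.

\begin{lem}\label{lem:var}
Let $C$ be as above. Let $L\geq0$ be bounded and upper semicontinuous on $\Cn$, and let $\beta\geq0$ be continuous on $S$. Put $C_\eps=\{z~;~\scal zx\leq H(x)-\eps\beta(x)\text{ for all }x\in S\}$. Then
\[
\limsup_{\eps\downarrow0}\frac1\eps\int_{C\setminus C_\eps}L\leq\int_S\beta\,(L\circ T)\operatorname{Jac}T\,d\sigma .
\]
\end{lem}

\begin{proof}
Place the origin in the interior of $C$. For small $\eps\geq0$ the radial function $R_\eps$ of $C_\eps$ satisfies
\[
1/R_\eps(\xi)=\max_{x\in S}\scal\xi x/(H(x)-\eps\beta(x)),
\]
so $(R_0-R_\eps)/\eps$ is uniformly bounded. For a.e.\ $\xi\in S$ the body $C$ has a unique outer normal $\nu$ at $R_0(\xi)\xi$. In that case the maximum points $x_\eps$ converge to $\nu$, and $H(x_\eps)\geq R_0(\xi)\scal\xi{x_\eps}$ yields
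\[
R_0(\xi)-R_\eps(\xi)\leq\eps\beta(x_\eps)/\scal\xi{x_\eps}.
\]
By polar coordinates, semicontinuity and Fatou's lemma, the upper limit in the statement is at most
\[
\int_SL(R_0\xi)\,\beta(\nu)\,\frac{R_0^{2n-1}}{\scal\xi\nu}\,d\sigma(\xi)=\int_{\p C}L\,\beta(\nu).
\]
The area formula for $T$ turns this surface integral into the required one.
\end{proof}

\section{Isodiametric inequality}\label{sec:ineq}

Throughout this section $E\subset\hn$ is a nonempty compact set with $\diam E\leq1$. Let $K$ be its projection on $\Cn$. By \eqref{e:ball}, $K$ has Euclidean diameter at most $1$. As in \cite{lrv}, for $z\in K$ we set
\[
f^+(z)=\max\{t~;~[z,t]\in E\},\qquad f^-(z)=\min\{t~;~[z,t]\in E\}.
\]
The functions $f^+$ and $-f^-$ are upper semicontinuous on $K$. We extend them by $0$ outside $K$ and put $L=f^+-f^-$. Then $L$ is upper semicontinuous on $\Cn$, and $0\leq L\leq h(0)=1/\pi$. Lemma~\ref{lem:dist} gives
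\begin{equation}\label{e:constraint}
f^+(z)-f^-(w)\leq1/\psi+Q_\psi(z,w)\qquad\text{for all }z,w\in K,~\psi\in(0,\pi).
\end{equation}
For $\rho\in[0,1/2]$ define
\[
\Psi(\rho)=\sup_X\int_XL,\qquad V(\rho)=\int_{\{|z|\leq\rho\}}\ell(|z|)\,dz,
\]
where $X$ runs over the Borel subsets of $\Cn$ of Euclidean diameter at most $2\rho$.

\begin{thm}\label{thm:main}
The function $V-\Psi$ is nondecreasing on $[0,1/2]$ and vanishes at $0$. In particular
\[
\leb(E)\leq\int L=\Psi(1/2)\leq V(1/2)=\leb(A).
\]
\end{thm}

Taking closures and dilating, one obtains the inequality stated in the introduction. The proof of Theorem~\ref{thm:main} rests on the following one-dimensional lemma.

\begin{lem}\label{lem:circle}
Let $\rho\in(1/\pi,1/2)$. Let $\chi:\R\to[0,1]$ and $F^\pm:\R\to\R$ be bounded Borel functions and let $c:\R\to\Cn$ be Lipschitz, all of them $\pi$-periodic. Put $g=\int_0^\pi(1-\chi)$. Assume that $F^+-F^-\leq1/\pi$, that
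\begin{equation}\label{e:hyp1}
\int_0^\pi|c|^2\leq\frac5{16}\,g,\qquad-J(c|_{[0,\pi]})\leq\frac52\,g,
\end{equation}
and that
\begin{equation}\label{e:hyp2}
F^+(\theta)-F^-(\theta+\delta)\leq m(\delta)+\rho^2Q_\delta(c(\theta),c(\theta+\delta))
\end{equation}
whenever $\delta\in(0,\pi)$ and $\chi(\theta)\chi(\theta+\delta)>0$. Then
\[
Y:=\int_0^\pi\chi\,(F^+-F^-)\leq\pi\,\ell(\rho),
\]
and the inequality is strict if $g>0$.
\end{lem}

\begin{proof}
Write $\ell=\ell(\rho)$ and $P=\pi-g$. If $P=0$ then $Y=0$, so assume $P>0$.
\smallskip

\textit{Step 1: the matching.} For $\tau\in\R$ let $\theta(\tau)$ be the least $\theta$ with $\int_0^\theta\chi=\tau$. This increasing map sends Lebesgue measure to $\chi\,d\theta$ and satisfies $\theta(\tau+P)=\theta(\tau)+\pi$. In particular $\chi(\theta(\tau))>0$ for a.e.\ $\tau$. If $G$ is $\pi$-periodic and locally integrable, then $\int_0^{\theta(\tau)}G-(\tau/P)\int_0^\pi G$ is $P$-periodic in $\tau$. Hence, for all $s>0$,
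\begin{equation}\label{e:cover}
\int_0^P\int_{\theta(\tau)}^{\theta(\tau+s)}G(\theta)\,d\theta\,d\tau=s\int_0^\pi G .
\end{equation}

Fix $s\in(0,P)$ and put $\delta(\tau)=\theta(\tau+s)-\theta(\tau)$. The difference $\delta(\tau)-s$ is the integral of $1-\chi$ over an interval of length at most $\pi$. So $s\leq\delta\leq s+g<\pi$, and \eqref{e:cover} gives $\int_0^P(\delta-s)\,d\tau=sg$. Since $M$ is convex,
\[
\int_0^PM(\delta)\,d\tau\leq(P-s)M(s)+sM(s+g).
\]
By periodicity, $Y=\int_0^P\big(F^+(\theta(\tau))-F^-(\theta(\tau+s))\big)\,d\tau$. Thus \eqref{e:hyp2} and Lemma~\ref{lem:elem}(i) imply
\begin{equation}\label{e:Y}
Y\leq\ell\,\big((P-s)M(s)+sM(s+g)\big)+\rho^2Z,
\end{equation}
where
\[
Z=\int_0^PQ_{\delta(\tau)}\big(c(\theta(\tau)),c(\theta(\tau+s))\big)\,d\tau .
\]

\textit{Step 2: three bounds for $Z$.} By \eqref{e:Q1} and \eqref{e:hyp1},
\begin{equation}\label{e:Z1}
Z\leq2\tan\frac{s+g}2\int_0^\pi\chi|c|^2\leq\frac58\,g\tan\frac{s+g}2 .
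\end{equation}
Next, part (ii) of Lemma~\ref{lem:action} with $k=2$, followed by part (i), bounds the integrand of $Z$ by $-J(c|_{[\theta(\tau+s),\theta(\tau+P)]})$. From \eqref{e:cover}, with $P-s$ in place of $s$, and from \eqref{e:hyp1} we get
\begin{equation}\label{e:Z2}
Z\leq\frac52\,g\,(P-s).
\end{equation}
Finally, let $s=P/k$ with an integer $k\geq2$. The numbers $\delta(\tau+js)$, $0\leq j<k$, have sum $\pi$, so Lemma~\ref{lem:action}(ii) gives
\begin{equation}\label{e:Z3}
Z\leq0 .
\end{equation}

The choice of $s$ will depend on how $g$ compares with
\[
g_*=\begin{cases}\vp^2/(3\pi-2\vp)&\text{if }\vp\leq2\pi/3,\\ \pi/7&\text{if }\vp>2\pi/3.\end{cases}
\]
Note that $g_*<\vp$.
\smallskip

\textit{Step 3: the case $g\leq g_*$.} Take $s=\vp-g$, so that $P-s=\alpha$. By \eqref{e:Z1} and \eqref{e:Z2} we have $\rho^2Z\leq\kappa\ell g$, and \eqref{e:Y} becomes
\[
\frac Y\ell\leq\pi-g\Big(1-\kappa-\frac{\alpha g}{\vp(\vp-g)}\Big).
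\]
The last fraction is at most $1/3$ if $\vp\leq2\pi/3$, and at most $3/22<0.14$ if $\vp>2\pi/3$. In both cases the bracket is positive by Lemma~\ref{lem:elem}(ii), and the conclusion follows.
\smallskip

\textit{Step 4: the case $g>g_*$.} Let $k\geq1$ be an integer, $s=P/k$ and $r=k\vp-\pi$. We have
\[
\frac Y\ell\leq(k-1)sM(s)+sM(s+g)=\pi+\frac{r(r+g)}{\pi+r}-\frac{g(\pi+r)}{\pi+(k-1)g}.
\]
For $k\geq2$ the inequality comes from \eqref{e:Y} and \eqref{e:Z3}. For $k=1$ it comes from $Y\leq P/\pi=P\,m(\pi)$ and Lemma~\ref{lem:elem}(i). The equality follows from $k\vp=\pi+r$, $k(\vp-s)=r+g$ and $k(s+g)=\pi+(k-1)g$. It is therefore enough to find $k$ such that
\begin{equation}\label{e:poly}
r\,(r+g)\,(\pi+(k-1)g)<g\,(\pi+r)^2 .
\end{equation}

If $\vp>2\pi/3$, take $k=1$, so that $r=-\alpha$. Since $\alpha<\pi/3$ and $g>\pi/7$, we get $\pi\alpha(\alpha-g)<4\pi^3/63<g\vp^2$, which is \eqref{e:poly}.

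If $\vp\leq2\pi/3$, let $k$ be an integer nearest to $\pi/\vp$, so that $|r|\leq\vp/2$. There are four possibilities.
\begin{itemize}
\item[(a)] $r\leq0$ and $g\geq|r|$. The left side of \eqref{e:poly} is nonpositive and the right side is positive.
\item[(b)] $r\leq0$ and $g<|r|$. Since $(k-1)|r|\leq\pi$, the left side is at most $\pi r^2\leq\pi\vp^2/4$. The right side exceeds $g_*(2\pi-\vp)^2/4$, which is at least $\pi\vp^2/4$ because $(2\pi-\vp)^2-\pi(3\pi-2\vp)=\alpha^2$.
\item[(c)] $r>0$ and $g\geq\vp-r$. Here $k\geq2$. Replacing $k$ by $k-1$ changes $r$ into $r-\vp<0$, and we argue as in (a).
\item[(d)] $r>0$ and $g<\vp-r$. Then $(k-1)(r+g)\leq(k-1)\vp\leq\pi$, so the left side is at most $\pi r^2+2\pi rg$. This is less than $g(\pi+r)^2$ because $g>\vp^2/(3\pi)>r^2/\pi$.\qedhere
\end{itemize}
\end{proof}

We now apply the lemma on the boundary of a body of constant width.

\begin{prop}\label{prop:boundary}
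Let $C$ have constant width $2\rho\in(0,1)$ and put $\Lambda=(L\circ T)\operatorname{Jac}T$. Then
\[
\int_S\min(\Lambda(x),\Lambda(-x))\,d\sigma(x)\leq\sigma(S)\rho^{2n-1}\ell(\rho)=V'(\rho).
\]
If equality holds and $\rho>1/\pi$, then $C$ is a Euclidean ball, $\p C\subset K$, and the mean value of $L$ on $\p C$ is $\ell(\rho)$.
\end{prop}

\begin{proof}
Let $\chi(x)=\det(I-W(x)^2)^{1/2}$ if $W(x)$ is defined and both $T(x)$ and $T(-x)$ lie in $K$, and let $\chi(x)=0$ otherwise. This is an even function with values in $[0,1]$. Bounding the minimum by the geometric mean and using \eqref{e:jac}, we get
\begin{equation}\label{e:min}
\min(\Lambda(x),\Lambda(-x))\leq\rho^{2n-1}\chi(x)\,\frac{L(T(x))+L(T(-x))}2 .
\end{equation}
Since $L\leq1/\pi$, this settles the case $\rho\leq1/\pi$.

Assume $\rho>1/\pi$. By Fubini's theorem, for a.e.\ $\xi\in S$ the matrix $W$ is defined at $x(\theta)=e^{i\theta}\xi$ for a.e.\ $\theta$. Fix such a $\xi$ and regard $\chi$, $v$ and $W$ as functions of $\theta$. Let $v_0$ be the mean of $v$ over a period, and set
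\[
c=v-v_0,\qquad F^\pm=\frac{f^\pm(T(x))+f^\pm(T(-x))}2+2\rho^2\im c\,\overline v_0 .
\]
These functions are $\pi$-periodic, and $F^+-F^-$ is the fraction in \eqref{e:min}. We check the two hypotheses of Lemma~\ref{lem:circle}.
\smallskip

\textit{Proof of \eqref{e:hyp2}.} Let primes denote values at $\theta+\delta$. Apply \eqref{e:constraint} with $\psi=\delta$ to the pairs $(T(x),T(-x'))$ and $(T(-x),T(x'))$, and take the average. The two pairs are $\rho(v,v')\pm\rho(x,-x')$, so the mixed terms of the quadratic form cancel. The averaged right side is
\[
1/\delta+\rho^2Q_\delta(x,-x')+\rho^2Q_\delta(v,v')=m(\delta)+\rho^2Q_\delta(v,v'),
\]
by \eqref{e:Q2} and $x'=e^{i\delta}x$. Since $Q_\delta(v,v')=Q_\delta(c,c')-2\im c\,\overline v_0+2\im c'\overline v_0$, we obtain \eqref{e:hyp2}.
\smallskip

\textit{Proof of \eqref{e:hyp1}.} The derivative $\dot c=W(ix)$ is orthogonal to $x$. Thus $\dot c=a\,ix+b$, where $a(\theta)$ is real and $b(\theta)$ is orthogonal to the complex line $\mathbb C\xi$. If $b\neq0$, the symmetry of $W$ gives $|W(b/|b|)|\geq\scal{W(b/|b|)}{ix}=|b|$. Apply Hadamard's inequality to $I-W^2$ in an orthonormal basis of $x^\perp$ that contains $ix$, and also $b/|b|$ when $b\neq0$. All diagonal entries lie in $[0,1]$, hence
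\[
\chi\leq\big((1-a^2-|b|^2)(1-|b|^2)\big)^{1/2}\leq1-\tfrac12a^2-|b|^2 .
\]
Therefore
\begin{equation}\label{e:energy}
\int_0^\pi\big(\tfrac12a^2+|b|^2\big)\leq g .
\end{equation}

The function $a\,e^{i\theta}$ is $\pi$-periodic with zero mean, and $a$ is real. So $a=\sum a_je^{ij\theta}$, where $j$ runs over the odd integers with $|j|\geq3$ and $|a_{-j}|=|a_j|$. Likewise $b=\sum b_ke^{ik\theta}$, where $k$ runs over the nonzero even integers. Then
\[
c=\sum_j\frac{a_j}{j+1}\,e^{i(j+1)\theta}\xi+\sum_k\frac{b_k}{ik}\,e^{ik\theta},
\]
and Parseval's identity and \eqref{e:J} give
\begin{align*}
\frac1\pi\int_0^\pi|c|^2&=\sum_{j\geq3}\Big(\frac1{(j+1)^2}+\frac1{(j-1)^2}\Big)|a_j|^2+\sum_k\frac{|b_k|^2}{k^2},\\
-\frac1\pi J(c|_{[0,\pi]})&=\sum_{j\geq3}\Big(\frac{j-1}{j+1}+\frac{j+1}{j-1}\Big)|a_j|^2+\sum_k\frac{k-2}k\,|b_k|^2 .
\end{align*}
The coefficients are at most $5/16$ in the first line and at most $5/2$ in the second. Since \eqref{e:energy} reads $\sum_{j\geq3}|a_j|^2+\sum_k|b_k|^2\leq g/\pi$, this proves \eqref{e:hyp1}.
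\smallskip

By Lemma~\ref{lem:circle}, the right side of \eqref{e:min} has mean at most $\rho^{2n-1}\ell(\rho)$ on the circle through $\xi$. Integrating over $\xi\in S$ gives the inequality. If equality holds, then $g=0$ for a.e.\ $\xi$, that is, $\chi=1$ a.e.\ on $S$. Then $W=0$ a.e., so $v$ is constant and $C$ is a ball. Almost all of $\p C$ lies in the closed set $K$, hence all of it does. The mean value of $L$ is read off from equality in the integrated form of \eqref{e:min}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may restrict the supremum defining $\Psi(\rho)$ to compact convex sets meeting $K$. By Blaschke's selection theorem it is attained. For $\rho>0$, by Subsection~\ref{sub:width} and since $L\geq0$, it is attained at a body $C$ of constant width $2\rho$. Shrinking $C$ by a homothety centered in $C$ gives, for $\rho'<\rho$,
\[
0\leq\Psi(\rho)-\Psi(\rho')\leq\frac1\pi\big(1-(\rho'/\rho)^{2n}\big)\,\mathcal L^{2n}(C).
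\]
Since $\mathcal L^{2n}(C)\leq(2\rho)^{2n}$, the function $\Psi$ is Lipschitz. Clearly $\Psi(0)=0$.

Let $\Psi$ be differentiable at $\rho\in(0,1/2)$. Let $\beta:S\to[0,2]$ be continuous with $\beta(x)+\beta(-x)=2$. The set $C_\eps$ of Lemma~\ref{lem:var} has width at most $2\rho-2\eps$ in every direction, so $\Psi(\rho-\eps)\geq\int_{C_\eps}L$. Hence $\Psi'(\rho)\leq\int_S\beta\Lambda\,d\sigma$. Such functions $\beta$ approximate $1+\operatorname{sign}(\Lambda(-x)-\Lambda(x))$ in $L^1(\sigma)$, and $\Lambda$ is bounded. With Proposition~\ref{prop:boundary} we conclude that
\begin{equation}\label{e:chain}
\Psi'(\rho)\leq\int_S\min(\Lambda(x),\Lambda(-x))\,d\sigma(x)\leq V'(\rho).
\end{equation}
Thus $V-\Psi$ is nondecreasing.
\end{proof}

\section{Isodiametric sets}\label{sec:sets}

Let $\F$ be the class of Lipschitz functions $f:\Cn\to\R$ that vanish on $\{|z|\geq1/\pi\}$ and satisfy
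\[
|\nabla f(z)+2iz|\leq2/\pi\qquad\text{for a.e.\ }|z|<1/\pi .
\]
For $f\in\F$ put
\[
A_f=\{[z,t]\in\hn~;~|z|\leq1/2,~2|t-f(z)|\leq\ell(|z|)\}.
\]
Then $0\in\F$, $A_0=A$, and $\leb(A_f)=\leb(A)$ by Fubini's theorem. We first check that these sets are competitors. This extends \cite[Propositions~4.1 and~4.5]{lrv}, which treat $f=0$ and small $f$ supported near the origin.

\begin{prop}\label{prop:diam}
We have $\diam A_f=1$ for every $f\in\F$.
\end{prop}

\begin{proof}
The compact set $A_f$ contains the points $[\pm z,0]$ with $|z|=1/2$, so $D=\diam A_f\geq1$. Assume $D>1$, and let $[z,t],[w,s]\in A_f$ be at distance $D$. Each fiber of $A_f$ has length at most $1/\pi$, so $z\neq w$ by \eqref{e:ball}. Thus $|z-w|=D\sin\psi/\psi$ for some $\psi\in(0,\pi)$. By Lemma~\ref{lem:dist} we may assume $t-s=D^2/\psi+Q_\psi(z,w)$.

Integrating the gradient bound along segments gives
\begin{equation}\label{e:lip}
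|f(y')-f(y)+2\scal{iy}{y'-y}|\leq\tfrac2\pi|y'-y|\qquad\text{for }|y|,|y'|\leq1/\pi .
\end{equation}
Suppose $|z|<1/\pi$. Lemma~\ref{lem:dist}, applied to $[w,s]$ and to the top points of the fibers near $z$, shows that $f-Q_\psi(\cdot,w)$ has a local maximum at $z$. Together with \eqref{e:lip} this forces $|\nabla_zQ_\psi(z,w)+2iz|\leq2/\pi$. But
\[
|\nabla_zQ_\psi(z,w)+2iz|=2\,|(i-\cot\psi)(z-w)|=2D/\psi>2/\pi .
\]
Similarly, if $|w|<1/\pi$, then $f+Q_\psi(z,\cdot)$ has a local minimum at $w$. This forces $|2iw-\nabla_wQ_\psi(z,w)|\leq2/\pi$, whereas the left side equals $2|(i+\cot\psi)(z-w)|=2D/\psi$.

Hence $|z|,|w|\geq1/\pi$. Both points then lie in $\overline B(0,1/2)$, which contradicts $D>1$.
\end{proof}

With Theorem~\ref{thm:main}, this shows that $C_I=\leb(A)$ and that every $A_f$ is isodiametric. To prove the converse we need one more lemma. We keep the notation of Section~\ref{sec:ineq}.

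\begin{lem}\label{lem:sphere}
Let $\rho\in(1/\pi,1/2)$. Assume that $\Sigma=\{|z|=\rho\}$ is contained in $K$ and that $L$ has mean value $\ell(\rho)$ on $\Sigma$. Then
\begin{equation}\label{e:touch}
\pm\big(f^\pm(z')-f^\pm(z)\big)\leq-\cot\tfrac\vp2\,(|z'|^2-\rho^2)+|z'-z|^2/\sin\vp
\end{equation}
for all $z\in\Sigma$ and $z'\in K$. In particular $f^+$ and $f^-$ are constant on $\Sigma$, and $L=\ell(\rho)$ there.
\end{lem}

\begin{proof}
Let $\Theta z=-e^{i\vp}z$. By \eqref{e:constraint} and \eqref{e:Q2},
\[
f^+(z)-f^-(\Theta z)\leq1/\vp+Q_\vp(z,\Theta z)=\ell(\rho)\qquad\text{for }z\in\Sigma .
\]
The left side is upper semicontinuous and has mean value $\ell(\rho)$, so equality holds everywhere on $\Sigma$. Now write \eqref{e:constraint} for the pairs $(z',\Theta z)$ and $(\Theta^{-1}z,z')$, and subtract the equalities for $(z,\Theta z)$ and $(\Theta^{-1}z,z)$. By \eqref{e:Q2} this gives \eqref{e:touch}. For $z,z'\in\Sigma$ it follows that $|f^\pm(z')-f^\pm(z)|\leq|z'-z|^2/\sin\vp$, so $f^\pm$ is constant on the connected set $\Sigma$.
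\end{proof}

\begin{thm}\label{thm:class}
A set $E\subset\hn$ of diameter one belongs to $\I$ if and only if $E=p\cdot A_f$ for some $p\in\hn$ and $f\in\F$.
\end{thm}

\begin{proof}
Only the necessity remains to be proved. Let $E\in\I$ have diameter one, so that $\leb(E)=\leb(A)$. By Theorem~\ref{thm:main}, $\Psi=V$ on $[0,1/2]$. Hence equality holds in \eqref{e:chain} for every $\rho\in(1/\pi,1/2)$.

A left translation of $E$ translates $K$ and $L$ in $\Cn$, so the conclusions of Lemma~\ref{lem:sphere} about $L$ hold for spheres with any center. By that lemma and Proposition~\ref{prop:boundary}, for each $\rho\in(1/\pi,1/2)$ there is a sphere $\Sigma_\rho\subset K$, of radius $\rho$ and center $a_\rho$, on which $L=\ell(\rho)$.
\smallskip

\textit{The spheres are concentric.} They are pairwise disjoint because $\ell$ is strictly decreasing on $(1/\pi,1/2)$. Two of them cannot lie outside each other, since $K$ has diameter at most $1<4/\pi$. So they are nested, and $\eta=|a_{\rho'}-a_\rho|\leq|\rho'-\rho|$.

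Fix $\rho$. Let $z'\in\Sigma_{\rho'}$ be at distance $\rho'+\eta$ from $a_\rho$, and let $z$ be its radial projection on $\Sigma_\rho$. Then $|z'-z|\leq2|\rho'-\rho|$, and adding the two inequalities \eqref{e:touch} gives, as $\rho'\to\rho$,
\[
\ell(\rho')-\ell(\rho)\leq-2\cot\tfrac\vp2\,\big((\rho'+\eta)^2-\rho^2\big)+O(|\rho'-\rho|^2).
\]
By \eqref{e:lprime} the left side is $-2\cot\frac\vp2\,(\rho'^2-\rho^2)+O(|\rho'-\rho|^2)$. Hence $\eta=O(|\rho'-\rho|^2)$, and $a_\rho$ is constant. After a left translation we may assume $a_\rho=0$. The closed set $K$ then contains $\{1/\pi\leq|z|\leq1/2\}$. Having diameter at most $1$, it is contained in $\{|z|\leq1/2\}$.
\smallskip

\textit{The outer part.} By Lemma~\ref{lem:sphere} the functions $f^\pm$ are radial on $\{1/\pi<|z|<1/2\}$. Apply \eqref{e:touch} to two points of a ray, in both orders. We find that the radial derivative of $\pm f^\pm$ exists and equals $-2\rho\cot(\vp/2)=\ell'(\rho)/2$. After a vertical translation, $f^\pm(z)=\pm\ell(|z|)/2$ on this open annulus. If $|z|=1/2$, semicontinuity gives $f^+(z)\geq0\geq f^-(z)$, while \eqref{e:ball} gives $f^+(z)\leq f^-(-z)$. So $f^\pm=0$ on $\{|z|=1/2\}$.
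\smallskip

\textit{The inner part.} Since $\int L=\leb(A)$ and $L\leq1/\pi$, we have $L=1/\pi$ a.e.\ on $\{|z|\leq1/\pi\}$, and hence everywhere on this ball by semicontinuity. In particular the ball lies in $K$. Put $f=(f^++f^-)/2$. On $\{|z|=1/\pi\}$ semicontinuity gives $\pm f^\pm\geq1/(2\pi)$, so $f=0$ there, and thus on all of $\{|z|\geq1/\pi\}$. For $|z|,|z'|\leq1/\pi$, \eqref{e:ball} yields
\[
f(z')-f(z)+2\scal{iz}{z'-z}\leq h(|z'-z|)-\tfrac1\pi=\tfrac2\pi|z'-z|+O(|z'-z|^2).
\]
It follows that $f$ is Lipschitz and that $f\in\F$.
\smallskip

We have shown that $E\subset A_f$, and the two sets have the same measure. Since $E$ is closed and $A_f$ is the closure of its interior, $E=A_f$.
\end{proof}

We end with two consequences. The first extends \cite[Theorem~4.4]{lrv} to all isodiametric sets. Recall that the Steiner symmetrization with respect to the $\Cn$-plane replaces each nonempty vertical fiber by the closed interval of the same length centered at $t=0$.

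\begin{cor}
Every $E\in\I$ has a left translate whose Steiner symmetrization is the dilate of $A$ of diameter $\diam E$. Moreover, the compact maximizers of the rotationally invariant problem of \cite{lrv} are exactly the rotationally invariant sets in $\I$.
\end{cor}

\begin{proof}
The Steiner symmetrization of $A_f$ is $A$. The two problems have the same supremum because $A$ is rotationally invariant.
\end{proof}

\begin{cor}\label{cor:constant}
For every $n\geq1$,
\[
C_I=\frac{\pi^n}{4^n\,(n+1)!}\left(\frac1\pi+\int_0^\pi\bigg[1-\Big(\frac{\sin(\psi/2)}{\psi/2}\Big)^{2n}\bigg]\frac{d\psi}{\psi^2}\right).
\]
\end{cor}

\begin{proof}
Regard $\vp$ as a function of $\rho=|z|$, with $\vp=\pi$ for $\rho\leq1/\pi$. By \eqref{e:lprime}, $\ell=1/\vp+\rho\ell'/2$. Integrate over $\{|z|\leq1/2\}$. An integration by parts gives $\int\rho\ell'\,dz=-2n\int\ell\,dz$, so $(n+1)C_I=\int\vp^{-1}\,dz$. Now write $1/\vp=1/\pi+\int_\vp^\pi\psi^{-2}\,d\psi$ and use Fubini's theorem, noting that $\vp<\psi$ if and only if $|z|>\sin(\psi/2)/\psi$.
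\end{proof}

For $n=1$, three integrations by parts give the value stated in the introduction. Finally, let $\mathcal H^{2n+2}$ and $\mathcal S^{2n+2}$ be the Hausdorff and spherical Hausdorff measures of $(\hn,d)$, built from the gauge $(\diam)^{2n+2}$, and put $c_n=C_I/\leb(B(0,1/2))$. It is proved in \cite{rigot} that $\leb=C_I\,\mathcal H^{2n+2}$, that $\mathcal S^{2n+2}=c_n\,\mathcal H^{2n+2}$, and that the $(2n+2)$-dimensional Besicovitch density constant of $(\hn,d)$ equals $1/c_n$. Corollary~\ref{cor:constant} makes all three statements explicit.

\end{document}
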